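\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\ekv}[2]{\begin{equation}\label{#1}#2\end{equation}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cH}{{\cal H}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Res}{\mathrm{Res}}

\title{Completeness of resonant states and convergent resonance expansions for randomly perturbed scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider scattering in odd dimension $n\ge3$ by a potential, an inhomogeneous medium or an obstacle, of arbitrary shape and with arbitrary trapping. After an arbitrarily small random perturbation, almost surely all resonances are simple and, after an explicit time, every wave with compactly supported data is locally equal to its absolutely convergent resonance series. For potentials and media the series represents the wave inside the scatterer for all $t>0$, and the resonant states are complete there. The main step is a bound in the whole complex plane for the continued resolvent, which inside the scatterer is polynomial.

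\medskip\centerline{\bf R\'esum\'e}\medskip

En dimension impaire, apr\`es une petite perturbation al\'eatoire d'un potentiel, d'un milieu ou d'un obstacle, les ondes sont presque s\^urement \'egales, localement et apr\`es un temps explicite, \`a la somme de leur s\'erie de r\'esonances. Pour les potentiels et les milieux, les \'etats r\'esonants forment un syst\`eme complet \`a l'int\'erieur du diffuseur.
\end{abstract}

\tableofcontents

\section{Introduction}

The number of resonances has been studied in great detail, and for typical scatterers it is known in several cases to follow a Weyl law. It is much less clear whether resonances also do what eigenvalues do, namely give a complete decomposition of the waves. We answer this question for almost every scatterer. The simplest case is that of
\ekv{in.1}{P=-\Delta+V\ \hbox{ on }\R^n,\qquad V\in L^\infty_{\rm comp}(\R^n),\quad n\ge3\hbox{ odd}.}

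The resolvent $R(\lambda)=(P-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $\Im\lambda\gg1$ to $\C$, and its poles $\lambda_l$ are the resonances. If they are simple, with singular parts $u_l\otimes u_l/(\lambda_l-\lambda)$, a formal change of contour gives
\ekv{in.2}{\frac{\sin t\sqrt P}{\sqrt P}=i\sum_l e^{-i\lambda_lt}\,u_l\otimes u_l .}
The $u_l$ are the resonant states. One would like to know whether (\ref{in.2}) is true, and whether the $u_l$ are complete in the region occupied by the scatterer.

In one dimension, and for each partial wave of a radial problem, results of this kind have long been known under conditions at the edge of the support. See T.~Regge \cite{Re58}, G.~Garc\'ia-Calder\'on and R.~Peierls \cite{GaPe76}, and P.T.~Leung, S.Y.~Liu and K.~Young \cite{LLY94}. For general scatterers, identities like (\ref{in.2}) underlie the singularity expansion method \cite{Ba76,Ra82} and the quasinormal mode expansions of optics \cite{La18}. As far as we know they have not been proved.

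What has been proved in higher dimension are expansions with a remainder. In the non-trapping case P.~Lax and R.~Phillips \cite{LaPh89} and B.~Vainberg \cite{Va89} showed that the finitely many terms with $\Im\lambda_l>-A$ give the wave locally up to $O_A(e^{-At})$. For trapping problems, expansions over resonances near the real axis are due to S.-H.~Tang and M.~Zworski \cite{TaZw00}, N.~Burq and M.~Zworski \cite{BuZw01} and P.~Stefanov \cite{St01}. The obstruction to summing over all resonances is that the general bounds on the cut-off resolvent away from its poles are of the size $\exp(C|\lambda|^{n+\epsilon})$, which the factor $e^{-i\lambda t}$ cannot compensate. Some assumption is needed in any case: T.~Christiansen \cite{Chr06} found complex potentials $V\neq0$ with no resonances at all.

For typical potentials there are many resonances. Their counting function has maximal order generically (T.~Christiansen and P.~Hislop \cite{ChHi05}), and there are sharp results for potentials supported in a ball (T.-C.~Dinh and D.-V.~Vu \cite{DiVu14}, T.~Cunningham \cite{Cu26}). Our starting point is the work of J.~Sj\"ostrand \cite{Sj14} on semi-classical potentials supported in a strictly convex set $\cO$. He showed that after a small random perturbation, with high probability, there are asymptotically as many resonances near the real axis as there are Dirichlet eigenvalues in $\cO$. This is the number one would need for a complete system in $\cO$, but a count says nothing about the states themselves.

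Roughly, our result is the following. Let $\cO$ be any bounded Lipschitz domain containing the potential, and add a random term supported in $\overline\cO$ which is as small as we like in $C^k$. Then almost surely
\ekv{in.3}{\|R(\lambda)\|_{L^2(\cO)\to L^2(\cO)}\le C\langle\lambda\rangle^N\Big(1+\frac1{\dist(\lambda,\Res)}\Big)\quad\hbox{for all }\lambda\in\C,}
where $\Res$ is the set of resonances. Up to a power of $\lambda$ this is the estimate for a self-adjoint operator. It follows that the resonant states are complete in $\cO$, and that (\ref{in.2}) holds in $\cO$ for all $t>0$. On larger sets (\ref{in.2}) holds after an explicit time. We also treat random media, $C^\infty$ perturbations, and Dirichlet obstacles with a randomly perturbed boundary.

In \cite{Sj14} the probabilistic step estimates a determinant. This is enough to count zeros, but it gives only an exponentially large bound on the inverse. We estimate instead the logarithmic derivatives of matrix elements of the resolvent with respect to the random parameters. From \cite{Sj14} we keep the idea of testing a symmetric operator against sharply localized potentials. The use of a fractional moment goes back to M.~Aizenman and S.~Molchanov \cite{AiMo93}. For matrices with a full Gaussian perturbation, polynomial bounds on spectral projections were obtained in \cite{BKMS21}. Simplicity of resonances for Baire generic potentials is due to F.~Klopp and M.~Zworski \cite{KlZw95}. The passage from resolvent bounds to completeness is the classical one of M.~Keldysh \cite{Ke71}.

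Our statements are almost sure or generic. They do not decide the question for a given real potential or obstacle. Even dimensions are not treated, and we do not claim that the waiting time outside the scatterer is optimal.

\section{The result}

Throughout, $n\ge3$ is odd, $\langle u,v\rangle=\int uv$ is the {\it bilinear} pairing, and $(u\otimes u)f=\langle u,f\rangle u$. We first state a concrete case.

\begin{theo}\label{re0}
Let $\cO\Subset\R^n$ be open with Lipschitz boundary, and let $k\in{\bf N}$, $\epsilon>0$. There is a probability measure on the set of real $W\in C^k(\R^n)$ with support in $\overline\cO$ and $\|W\|_{C^k}\le\epsilon$, with the following property. For every $V_0\in L^\infty(\R^n)$ vanishing outside $\cO$ and almost every $W$, the operator $P=-\Delta+V_0+W$ satisfies:
\begin{itemize}
\item[1)] All resonances are simple, and (\ref{in.3}) holds for some $C$, $N$.
\item[2)] The pairs $(u_l,-i\lambda_lu_l)$ span a dense subspace of $H^1(\cO)\times L^2(\cO)$.
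\item[3)] As operators on $L^2(\cO)$, the two sides of (\ref{in.2}) are equal for $t>0$. The series converges absolutely in the sense of distributions in $t$, and in operator norm for each sufficiently large $t$.
\end{itemize}
\end{theo}

We now describe the perturbations. Fix $0\le\phi\in C_0^\infty(]-1,1[^n)$ with $\sum_{\nu\in{\bf Z}^n}\phi(x-\nu)=1$. For $\iota=(j,\nu)\in{\bf N}\times{\bf Z}^n$ put
$$\phi_\iota(x)=\phi(2^jx-\nu),\qquad Q_\iota=2^{-j}\big(\nu+\,]-1,1[^n\big).$$
With an index set $I$ specified below, let
\ekv{re.1}{q=\sum_{\iota=(j,\nu)\in I}\sigma_j\alpha_\iota\phi_\iota .}
The $\alpha_\iota$ are independent random variables with values in $[-1,1]$ and uniformly bounded densities. We take either
\ekv{re.2}{\sigma_j=\delta2^{-sj}\quad\hbox{with a fixed }s\ge4,}
or
\ekv{re.3}{\sigma_j=\delta2^{-j^2}.}
Then $\|q\|_{C^k}=O(\delta)$, for $k<s$ in the first case and for all $k$ in the second.

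Let $\cO\Subset B(0,a)$ be open with Lipschitz boundary. Let $V_0,m_0\in L^\infty(\R^n)$, where $V_0$ may be complex and $m_0$ is real with a positive lower bound. Assume that $V_0=0$ and $m_0=1$ outside $\cO$. We consider
\ekv{re.4}{L(\lambda)=-\Delta+V-\lambda^2m\quad\hbox{in }\Omega}
in three situations.
\begin{itemize}
\item[(P)] {\it Potentials.} $\Omega=\R^n$, $I=\{\iota;\,Q_\iota\subset\cO\}$, $V=V_0+q$, $m=m_0$.
\item[(M)] {\it Media.} $\Omega$ and $I$ are as in (P), $V=0$, $m=m_0+q$.
\item[(D)] {\it Obstacles.} $\partial\cO$ is smooth, $\R^n\setminus\overline\cO$ is connected, $V=0$, $m=1$, and $I=\{\iota;\,Q_\iota\cap\partial\cO\ne\emptyset\}$. Fix $Z\in C_0^\infty(B(0,a);\R^n)$ equal to the exterior unit normal on $\partial\cO$. Put $\Psi(x)=x+q(x)Z(x)$ and $\Omega=\R^n\setminus\Psi(\overline\cO)$, with the Dirichlet condition on $\partial\Omega$. Functions on $\Omega$ are extended by $0$.
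\end{itemize}
In (P) the constant $\delta>0$ is arbitrary. In (M) and (D) it is small enough, depending on $m_0$, or on $\cO$ and $Z$.

Let $R(\lambda)$ be the meromorphic continuation of $L(\lambda)^{-1}$ from $\Im\lambda\gg1$, and let $\Res=\{\lambda_l\}$ be its set of poles. Let $w(t)=E(t)f$ solve
$$m\partial_t^2w-\Delta w+Vw=0,\qquad w(0)=0,\quad m\partial_tw(0)=f .$$
Then $R(\lambda)=\int_0^\infty e^{i\lambda t}E(t)dt$ for $\Im\lambda\gg1$.

We observe the waves in a set $X$, to which we attach a number $d$. The two choices are
\ekv{re.5}{X=B(0,\rho),\quad d=a+\rho,\qquad\hbox{with }\rho>a,}
\ekv{re.6}{X=\cO,\quad d=0,\qquad\hbox{in the cases (P) and (M).}}
Put $T(\lambda)=1_XR(\lambda)1_X$, acting on $L^2(X)$. We always write
$$r=r(\lambda)=2+|\lambda|,\qquad y=y(\lambda)=\max(0,-\Im\lambda),$$
$$M(\lambda)=r^N\ \hbox{ under (\ref{re.2})},\qquad M(\lambda)=e^{N(\ln r)^2}\ \hbox{ under (\ref{re.3})}.$$
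The main estimate is:

\begin{theo}\label{re1}
Fix $X$ as in (\ref{re.5}) or (\ref{re.6}). There is $N>0$ such that almost surely the following holds. Near each resonance,
\ekv{re.7}{R(\lambda)=\frac{u_l\otimes u_l}{\lambda_l-\lambda}+\hbox{holomorphic},}
where $u_l\in H^2_{\rm loc}(\overline\Omega)$ does not vanish identically on $X$. There is a random constant $C_\alpha$ such that for all $l$ and all $\lambda\in\C\setminus\Res$,
\ekv{re.8}{\|u_l\|^2_{L^2(X)}\le C_\alpha M(\lambda_l)e^{2dy(\lambda_l)},}
\ekv{re.9}{\|T(\lambda)\|\le C_\alpha M(\lambda)e^{2dy}\Big(1+\frac1{\dist(\lambda,\Res)}\Big).}
\end{theo}

Write $\widehat\varphi(\lambda)=\int e^{-i\lambda t}\varphi(t)dt$.

\begin{theo}\label{re2}
Almost surely, for every $\varphi\in C_0^\infty(]2d,\infty[)$, assumed to be in some Gevrey class under (\ref{re.3}), we have
\ekv{re.10}{\int\varphi(t)\,1_XE(t)1_X\,dt=i\sum_l\widehat\varphi(\lambda_l)\,u_l\otimes u_l .}
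The series converges absolutely in the operator norm on $L^2(X)$. In the case (P) with $m=1$ and (\ref{re.2}), we also have $1_XE(t)1_X=i\sum_le^{-i\lambda_lt}u_l\otimes u_l$, with absolute convergence in norm, for every sufficiently large $t$.
\end{theo}

\begin{theo}\label{re3}
In the cases (P) and (M), almost surely the pairs $(u_l,-i\lambda_lu_l)$ span a dense subspace of $H^1(\cO)\times L^2(\cO)$.
\end{theo}

Theorem \ref{re0} is the case (P), (\ref{re.2}), (\ref{re.6}) of these three theorems, with $m_0=1$, $s>k$ and $\delta$ small. We note two consequences.

\begin{cor}\label{re4}
Almost surely the following holds. Let $w_0,w_1\in L^2(X)$, and let $w=\partial_tE(t)mw_0+E(t)mw_1$ be the wave with these Cauchy data. If $\|w(t)\|_{L^2(X)}=O(e^{-At})$ as $t\to+\infty$ for every $A$, then $w=0$ in $X$ for $t>2d$.
\end{cor}

\begin{cor}\label{re5}
In the Fr\'echet space of real $V\in C^\infty(\R^n)$ with support in $\overline\cO$, there is a dense $G_\delta$ set of $V$ for which the Cauchy data of the generalized resonant modes of $-\Delta+V$ are complete in $H^1(\cO)\times L^2(\cO)$.
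\end{cor}

\section{Some elements of the proof}

Consider the case (P) with $X=\cO$. Fix $f$, and put $u=R(\lambda)f$ and $G=\langle u,f\rangle$. Since $R(\lambda)$ is symmetric for the bilinear pairing,
\ekv{ou.1}{\frac{\partial G}{\partial\alpha_\iota}=-\sigma_j\int\phi_\iota u^2 .}
The right hand side is quadratic in $u$, while $G$ is linear in $u$.

As a function of $\alpha_\iota$, $G$ is a quotient of two holomorphic functions of size at most $\exp(r^C)$ (Section \ref{de}). Its logarithmic derivative is therefore, most of the time, only of size $r^C$ (Section \ref{lo}). On the other hand, $u$ varies little over distances $r^{-C}$, even near $\partial\cO$ and for $\lambda$ deep in the lower half-plane (Section \ref{ma}). Hence, for $2^j=r^C$, the integrals in (\ref{ou.1}) control $\|u\|^2$. Together these facts give
$$\|u\|^2\le r^C(1+|G|)\le r^C(1+\|u\|\,\|f\|),$$
which is a polynomial bound on $u$.

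At a pole, (\ref{ou.1}) shows that the resonance is simple, and that it moves with velocity $\sigma_j\int\phi_\iota u_l^2$ when $\alpha_\iota$ varies (Section \ref{va}). The paths of all the resonances in a disc have polynomially bounded total length (Section \ref{lo}), and this bounds the $u_l$.

Below, $C$ denotes non-random constants, independent of $\lambda$, $\iota$ and $f$. As $r\ge2$, a factor $r^C$ absorbs constant factors. Norms without an index are $L^2$ norms or the corresponding operator norms.

We use two standard facts about the free resolvent $R_0(\lambda)$, see \cite[Section 3.1]{DyZw19}. It is entire, and for $\chi\in C_0^\infty(\R^n)$,
\ekv{ou.2}{\|\chi R_0(\lambda)\chi\|_{H^{p}\to H^{p+2}}\le Cr,\qquad\Im\lambda\ge0,\quad-2\le p\le0.}
Moreover $R_0(\lambda)=R_0(-\lambda)+S(\lambda)$, where $S(\lambda)$ has the kernel
\ekv{ou.3}{S(\lambda;x,x')=c_n\lambda^{n-2}\int_{S^{n-1}}e^{i\lambda\omega\cdot(x-x')}d\omega .}
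This kernel is entire. On bounded sets of $\C^{2n}$ it is bounded by $e^{Cr}$.

\section{Determinants and a priori bounds}\label{de}

Let $e_k=1_Xe^{ik\cdot x/\rho}$, $k\in{\bf Z}^n$, where we take $\rho=a$ when $X=\cO$. Let ${\cal F}$ be the set of finite linear combinations of the $e_k$ with coefficients in ${\bf Q}+i{\bf Q}$. It is countable and dense in $L^2(X)$. Put
$$G_f=\langle T(\lambda)f,f\rangle,\qquad G_k=G_{e_k}.$$
Fix $\iota\in I$, freeze all the other parameters in $[-1,1]$, and write $\zeta=\alpha_\iota$.

\begin{prop}\label{de1}
There are a constant $\mu>0$ and a holomorphic function $D(\zeta,\lambda)$ on $\{|\zeta|<3\}\times\C$ such that
\ekv{de.1}{|D(\zeta,\lambda)|\le\exp(r^C),\qquad|D(\zeta,i\mu)|\ge1/C .}
For $\zeta\in[-1,1]$, every resonance is a zero of $D(\zeta,\cdot)$. For $f\in{\cal F}$, the product $DG_f$ extends holomorphically to $\{|\zeta|<3\}\times\C$, and
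\ekv{de.2}{|DG_k|\le\exp(r^C+C|k|).}
The constants do not depend on $\iota$ or on the frozen parameters.
\end{prop}

\begin{proof}
In the case (D) we pull back by $\Psi$ to $\Omega_0=\R^n\setminus\overline\cO$. In the other cases put $\Omega_0=\R^n$. We are then dealing with
$$L(\lambda)=-\mathrm{div}(b\nabla)+V-\lambda^2m\quad\hbox{on }H^1_0(\Omega_0),$$
where $b=1$ in (P) and (M), while in (D) we have $m=\det\Psi'$ and $b=m(\Psi')^{-1}({}^t\Psi')^{-1}$. The coefficients are holomorphic in $|\zeta|<3$, uniformly bounded, and equal to those of $-\Delta-\lambda^2$ outside $B(0,a)$. Also $\|b-1\|\le1/2$ and $\Re m\ge1/C$. For large $\mu$ we therefore have
\ekv{de.3}{\Re\langle L(i\mu)v,\overline v\rangle\ge C^{-1}(\|\nabla v\|^2+\mu^2\|v\|^2),\qquad v\in H_0^1(\Omega_0).}
Thus $Q=L(i\mu)^{-1}$ exists, is holomorphic in $\zeta$, and is $O(1/\mu):L^2\to H^1_0$.

We use the usual gluing construction (cf.\ \cite[Section 4.2]{DyZw19}). Take $\chi_0,\chi_1,\chi_2\in C_0^\infty$, with $\chi_0=1$ near $\overline{B(0,a)}$ and $\chi_{p+1}=1$ near the support of $\chi_p$. Let $B$ be a ball containing $X$ and these supports. On $L^2(\Omega_0\cap B)$ put
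$${\cal E}=(1-\chi_0)R_0(\lambda)(1-\chi_1)+\chi_2Q\chi_1 .$$
Then $L(\lambda){\cal E}=1+K$, where
$$K=[\Delta,\chi_0]R_0(\lambda)(1-\chi_1)-[\Delta,\chi_2]Q\chi_1-(\lambda^2+\mu^2)m\chi_2Q\chi_1 .$$
Fix $\mu$ so large that $\|K\|\le1/2$ at $\lambda=i\mu$. On $L^2(\Omega_0\cap B)$, the continuation of $L(\lambda)^{-1}$ is ${\cal E}(1+K)^{-1}$.

We estimate the singular values of $K$. The operators $\chi_2Q\chi_1$ and, by interior regularity, $[\Delta,\chi_2]Q\chi_1$ are bounded from $L^2$ to $H^1_0(B)$. For $\Im\lambda\ge0$, (\ref{ou.2}) shows that the first term of $K$ maps to $H^1_0(B)$ with norm $O(r)$. For $\Im\lambda<0$ the same holds after subtracting the contribution of $S(\lambda)$. If we replace the kernel (\ref{ou.3}) by its Taylor polynomial of degree $h$ in $x$, we approximate that contribution within $e^{Cr-h}$ by an operator of rank $O(h^n)$. Hence
$$s_p(K)\le Cr^2p^{-1/n}+\exp(Cr-p^{1/n}/C),\qquad p\ge1 .$$

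Put $D=\det(1+K^{n+2})$. By \cite[Chapters II, IV, V]{GoKr69}, the operator $D\,(1+K^{n+2})^{-1}$ is holomorphic, and both its norm and $|D|$ are at most
$$\prod_p\big(1+s_p(K)^{n+2}\big)\le\exp(r^C).$$
At $\lambda=i\mu$, the operator $K^{n+2}$ has norm $\le1/2$ and bounded trace norm, so $|D|\ge1/C$. Since $n+2$ is odd,
$$(1+K)^{-1}=(1-K+\dots+K^{n+1})(1+K^{n+2})^{-1}.$$
Thus $D\,1_BL(\lambda)^{-1}1_B$ is holomorphic and of norm $\le\exp(r^C)$. The range of $K$ is supported in the support of $\chi_2$, so $D$ does not change when $B$ is enlarged. Hence all resonances are zeros of $D$.

In (P) and (M) this completes the proof. In (D) we have $G_f=\langle L(\lambda)^{-1}F,F\rangle$ on $\Omega_0$, with $F=m\,f\circ\Psi$. Since $\Psi$ is the identity outside $B(0,a)$ and $f$ is a trigonometric polynomial on $X$, the function $F$ is holomorphic in $\zeta$. For $f=e_k$ its norm is at most $Ce^{C|k|}$.
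\end{proof}

By Jensen's formula, (\ref{de.1}) implies that
\ekv{de.4}{\#\big(\Res\cap\{|\lambda|\le\varrho\}\big)\le\varrho^C,\qquad\varrho\ge2 .}

\section{Logarithmic derivatives and moving zeros}\label{lo}

In this section $\varrho\ge\max(2,\mu)$ and $A\ge1$. We assume that $D$ and $H$ are holomorphic on $\{|\zeta|<3\}\times\C$, and that
\ekv{lo.1}{|D|,\,|H|\le e^A\ \hbox{ for }|\lambda|\le20\varrho,\qquad|D(\zeta,i\mu)|\ge e^{-A}.}
Lebesgue measure on $\C$ is denoted by ${\cal L}(d\lambda)$. Put
$$\beta(\lambda)=2+A-\ln|D(0,\lambda)|,$$
so that $\beta\ge2$ for $|\lambda|\le20\varrho$. The sub-mean value inequality on the disc $|\lambda-i\mu|\le3\varrho$ gives
\ekv{lo.2}{\int_{|\lambda|\le2\varrho}\beta(\lambda)\,{\cal L}(d\lambda)\le C\varrho^2A .}

The first lemma is a form of Nevanlinna's lemma on the logarithmic derivative.

\begin{lemma}\label{lo1}
The function $G=H/D$ satisfies
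$$\int_{|\lambda|\le\varrho}\int_{-1}^1\Big(\frac{|\partial_\zeta G|}{1+|G|}\Big)^{1/2}d\zeta\,{\cal L}(d\lambda)\le C\varrho^2A .$$
\end{lemma}

\begin{proof}
Let $F$ be holomorphic in $|\zeta|<3$ with $|F|\le e^\beta|F(0)|$, where $\beta\ge1$ and $F(0)\neq0$. By Jensen's formula, $F$ has $O(\beta)$ zeros $\zeta_p$ in $|\zeta|\le2$. Divide them out and apply the Borel--Carath\'eodory inequality to the logarithm of the quotient. This gives
$$\frac{F'}F=\sum_p\frac1{\zeta-\zeta_p}+O(\beta),\qquad|\zeta|\le1 .$$
Since the square root is subadditive, it follows that
\ekv{lo.3}{\int_{-1}^1|F'/F|^{1/2}d\zeta\le C\beta .}

Fix $\lambda$ with $D(0,\lambda)\ne0$, and choose $c\in\{0,2\}$ with $|G(0,\lambda)-c|\ge1$. Then (\ref{lo.3}) applies, with $\beta=\beta(\lambda)$, both to $D$ and to $F=H-cD$. Moreover
$$\frac{|\partial_\zeta G|}{2+|G|}\le\Big|\frac{\partial_\zeta G}{G-c}\Big|\le\Big|\frac{\partial_\zeta F}F\Big|+\Big|\frac{\partial_\zeta D}D\Big| .$$
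It remains to integrate in $\lambda$ and use (\ref{lo.2}).
\end{proof}

The curve $\{D=0\}$ contains no line $\zeta=\mathrm{const}$. Outside a countable set of points it is therefore locally the graph of a holomorphic function $\lambda=\lambda(\zeta)$.

\begin{lemma}\label{lo2}
Summing for each $\zeta$ over the distinct local branches, we have
$$\int_{-1}^1\sum_{|\lambda(\zeta)|\le\varrho}|\lambda'(\zeta)|\,d\zeta\le C\varrho^3A^2 .$$
\end{lemma}

\begin{proof}
In the polydisc $U=\{|\zeta|<2,\ |\lambda|<2\varrho,\ |\widetilde\lambda|<2\varrho\}$ consider
$$\Gamma=\Big\{(\zeta,\lambda,\widetilde\lambda)\in U;\ D(\zeta,\lambda)=0,\ D\big(\overline\zeta,\overline{\widetilde\lambda}\big)=0\Big\}.$$
This is an analytic set with finite fibres over $\zeta$, hence a complex curve. Its area is the sum of the areas of its three coordinate projections, counted with multiplicity.

By Jensen's formula, $D(\zeta,\cdot)$ has $O(A)$ zeros in $|\lambda|<2\varrho$, and $D(\cdot,\lambda)$ has $O(\beta(\lambda))$ zeros in $|\zeta|<2$. Thus $\Gamma$ has $O(A^2)$ points over each $\zeta$, and $O(A\beta(\lambda))$ points over almost every $\lambda$. The projection to $\widetilde\lambda$ is treated in the same way. By (\ref{lo.2}), the area of $\Gamma$ is $O(\varrho^2A^2)$.

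Let $w$ be one of the linear functions $(\lambda+\widetilde\lambda)/2$ and $(\lambda-\widetilde\lambda)/2i$. Then $|\Im w|$ is plurisubharmonic, so $dd^c|\Im w|$ defines a positive measure on $\Gamma$. Take $0\le\chi\in C_0^\infty(U)$, equal to $1$ when $|\zeta|\le1$ and $|\lambda|,|\widetilde\lambda|\le\varrho$, with second derivatives bounded independently of $\varrho$. The current of integration on $\Gamma$ is closed, so, as in the Chern--Levine--Nirenberg inequality \cite[Chapter III]{De},
\ekv{lo.4}{\int_\Gamma\chi\,dd^c|\Im w|=\int_\Gamma|\Im w|\,dd^c\chi\le C\varrho^3A^2 .}

A branch $\lambda(\zeta)$, defined near a real point, gives a piece of $\Gamma$ parametrized by $\zeta\mapsto\big(\zeta,\lambda(\zeta),\overline{\lambda(\overline\zeta)}\big)$. On this piece $w$ is holomorphic in $\zeta$. For real $\zeta$ it equals $\Re\lambda(\zeta)$, respectively $\Im\lambda(\zeta)$. Hence the part of the measure $\Delta_\zeta|\Im w|$ carried by the real axis is $2|\Re\lambda'(\zeta)|d\zeta$, respectively $2|\Im\lambda'(\zeta)|d\zeta$. Distinct branches give disjoint arcs of $\Gamma$, and the lemma follows from (\ref{lo.4}).
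\end{proof}

\section{Regularity on the scatterer}\label{ma}

The estimates of this section are deterministic and uniform in $\alpha$. Let $Y$ be an open subset of a fixed ball which is a union of congruent copies of a fixed bounded open convex cone. This holds for $\cO$ and for $X$, and uniformly in $\alpha$ for $\Psi(\cO)$. Put $Y_r=Y+B(0,r^{-2})$.

\begin{lemma}\label{ma1}
If $F\in H^{-1}(\R^n)$ is supported in a fixed ball, then for all $\lambda\in\C$,
$$\|R_0(\lambda)F\|_{H^1(Y_r)}\le r^C\big(\|R_0(\lambda)F\|_{L^2(Y)}+\|F\|_{H^{-1}}\big).$$
\end{lemma}

\begin{proof}
For $\Im\lambda\ge0$ this follows from (\ref{ou.2}). For $\Im\lambda<0$ write $R_0(\lambda)F=R_0(-\lambda)F+S(\lambda)F$. The first term is bounded in $H^1(Y_r)$ by $Cr\|F\|_{H^{-1}}$. The second is entire, and bounded by $e^{Cr}\|F\|_{H^{-1}}$ on any fixed complex ball. So it differs from a Taylor polynomial $p$, of degree $h\le Cr$, by at most $\|F\|_{H^{-1}}$ in $C^1(Y_r)$. It suffices to prove that $\|p\|_{C^1(Y_r)}\le r^C\|p\|_{L^2(Y)}$.

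On each of the cones $\Lambda\subset Y$, Markov's inequality for convex bodies \cite{Wi74} states that
$$\sup_\Lambda|\nabla p|\le Ch^2\sup_\Lambda|p| .$$
Thus $|p|$ exceeds half of its maximum on a part of $\Lambda$ of volume $\ge h^{-2n}/C$, and so $\sup_Y|p|\le Ch^n\|p\|_{L^2(Y)}$. Iterating Markov's inequality gives $\sup_Y|\partial^\gamma p|\le(Ch^2)^{|\gamma|}\sup_Y|p|$ for all $\gamma$. Since $h^2r^{-2}\le C$, Taylor's formula at points of $Y$ now gives $\|p\|_{C^1(Y_r)}\le Ch^2\sup_Y|p|$.
\end{proof}

We next introduce the part of $u=R(\lambda)f$, $f\in L^2(X)$, which is seen by the perturbation. In the cases (P) and (M) put
$$\Sigma=\cO,\qquad\cH=H^1(\cO),\qquad\tau(\lambda)f=u|_{\cO}.$$
In the case (D), let ${\bf n}$ be the unit normal of $\partial\Omega$ pointing into $\Omega$. Let $J$ be the product of $Z\cdot({\bf n}\circ\Psi)$ and the surface Jacobian of $\Psi:\partial\cO\to\partial\Omega$. Then $J$ is close to $1$ in $C^2$. Put
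$$\Sigma=\partial\cO,\qquad\cH=H^{1/2}(\partial\cO),\qquad\tau(\lambda)f=J^{1/2}(\partial_{\bf n}u)\circ\Psi .$$

\begin{prop}\label{ma2}
If $\lambda$ is not a resonance, then
\ekv{ma.1}{\|Tf\|\le r^C\big(e^{dy}\|\tau f\|+e^{2dy}\|f\|\big),}
\ekv{ma.2}{\|\tau f\|_{\cH}\le r^C\big(\|\tau f\|+\|f\|\big),}
\ekv{ma.3}{\|Tf\|_{H^1(X)}\le r^C\big(\|Tf\|+\|f\|\big).}
\end{prop}

\begin{proof}
We have
\ekv{ma.4}{u=R_0(\lambda)(1_\Omega f+F_0)\quad\hbox{in }\R^n,}
where $F_0=-(V-\lambda^2(m-1))u$ in (P) and (M), and $F_0=-(\partial_{\bf n}u)\delta_{\partial\Omega}$ in (D). Indeed, this holds for $\Im\lambda\gg1$ and both sides are meromorphic. The distribution $F_0$ is supported in a fixed compact subset of $B(0,a)$, and
\ekv{ma.5}{\|F_0\|_{H^{-1}}\le r^C\|\tau f\| .}

When $X=\cO$, (\ref{ma.1}) is trivial. When $X=B(0,\rho)$, it follows from (\ref{ou.2}), (\ref{ma.4}) and (\ref{ma.5}), because for $\Im\lambda<0$ the kernel (\ref{ou.3}) and its gradient are bounded by $r^Ce^{y|x-x'|}$ at real points.

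In (P) and (M), (\ref{ma.2}) is Lemma \ref{ma1} with $Y=\cO$. In (D) we apply the lemma with $Y=\Psi(\cO)$, where $u=0$, and get
$$\|u\|_{H^1(Y_r)}\le r^C(\|\tau f\|+\|f\|).$$
Let $\chi\in C_0^\infty(Y_r)$ be equal to $1$ near $\overline Y$, with derivatives of order $\le2$ bounded by $r^C$. The $H^2$ estimate for the Dirichlet problem, applied to $\chi u$, and the trace theorem then give (\ref{ma.2}).

Finally, $\|\tau f\|\le r^C(\|Tf\|+\|f\|)$. This is trivial in (P) and (M), and in (D) it follows from the same $H^2$ estimate with a fixed cutoff supported in $X$. Lemma \ref{ma1} with $Y=X$ now gives (\ref{ma.3}).
\end{proof}

In the following, $\sum_\nu$ is taken over the $\nu$ with $(j,\nu)\in I$. There are $O(2^{jn})$ of them.

\begin{lemma}\label{ma3}
For $g\in\cH$ and all sufficiently large $j$,
$$\|g\|^2\le\sum_\nu\Big|\int_\Sigma\phi_{j,\nu}\,g^2\Big|+C2^{-j/2}\|g\|_{\cH}^2 .$$
\end{lemma}

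\begin{proof}
For $\iota=(j,\nu)$ let $B_\iota=Q_\iota$ if $\Sigma=\cO$. If $\Sigma=\partial\cO$, let $B_\iota$ be the intersection of $\Sigma$ with the doubled cube. Let $c_\iota$ be the mean value of $g$ over $B_\iota$. Comparing $g^2$ with the constant $c_\iota^2$, we get
$$\int\phi_\iota|g|^2\le\Big|\int\phi_\iota g^2\Big|+2\|g-c_\iota\|_{L^2(B_\iota)}\|g+c_\iota\|_{L^2(B_\iota)} .$$
For fixed $j$ the sets $B_\iota$ have bounded overlap, so $\sum_\nu\|g+c_\iota\|^2_{L^2(B_\iota)}\le C\|g\|^2$. Also $\sum_\nu\|g-c_\iota\|^2_{L^2(B_\iota)}\le C2^{-j}\|g\|^2_{\cH}$. For $H^1$ this is Poincar\'e's inequality, and for $H^{1/2}$ it follows from the double integral expression of the norm.

If $\Sigma=\partial\cO$, then $\sum_\nu\phi_{j,\nu}=1$ on $\Sigma$. If $\Sigma=\cO$, this holds outside a boundary layer of width $C2^{-j}$. As $\partial\cO$ is Lipschitz, the integral of $|g|^2$ over the layer is at most $C2^{-j}\|g\|^2_{H^1}$. The lemma follows by summing over $\nu$.
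\end{proof}

Combining the lemma with (\ref{ma.2}), we find a constant $C_0$ such that
\ekv{ma.6}{\|\tau f\|^2\le2\sum_\nu\Big|\int_\Sigma\phi_{j,\nu}(\tau f)^2\Big|+\|f\|^2\qquad\hbox{whenever }2^j\ge r^{C_0}.}

We also need to reduce to finitely many right hand sides.

\begin{lemma}\label{ma4}
There is a constant $C_1$ such that $\|T(\lambda)\|\le1+C\sum_{|k|\le r^{C_1}}\|T(\lambda)e_k\|$.
\end{lemma}

\begin{proof}
Let $v\in H^1(X)$. Extend $\overline v$ to the torus $\R^n/2\pi\rho{\bf Z}^n$ by an extension operator which is bounded both on $L^2$ and on $H^1$. Expanding in a Fourier series, we get for $h\ge1$,
$$\|v\|^2=\langle v,\overline v\rangle\le C\|v\|\Big(\sum_{|k|\le h}|\langle v,e_k\rangle|+h^{-1}\|v\|_{H^1(X)}\Big).$$
Take $v=Tf$. Since $T$ is symmetric, $\langle v,e_k\rangle=\langle f,Te_k\rangle$. By (\ref{ma.3}), the last term can be absorbed when $h=r^{C_1}$ with $C_1$ large.
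\end{proof}

\section{Dependence on the perturbation}\label{va}

Write $\partial_\iota=\partial/\partial\alpha_\iota$. Put $\kappa=1$ in (P) and (D), and $\kappa=-\lambda^2$ in (M).

\begin{lemma}\label{va1}
For $f\in{\cal F}$ and $\iota=(j,\nu)\in I$, we have the identity of meromorphic functions
\ekv{va.1}{\partial_\iota G_f=-\kappa\sigma_j\int_\Sigma\phi_\iota\,(\tau f)^2 .}
\end{lemma}

\begin{proof}
It suffices to consider $\Im\lambda\gg1$. In (P) and (M) we have $\partial_\iota R=-R(\kappa\sigma_j\phi_\iota)R$, and $R$ is symmetric.

In (D), (\ref{va.1}) is Hadamard's variational formula \cite[Chapter 5]{HePi18}. The boundary moves with velocity $\xi=(\sigma_j\phi_\iota Z)\circ\Psi^{-1}$. The derivative $\dot u$ of $u=R(\lambda)f$ solves $(-\Delta-\lambda^2)\dot u=0$ in $\Omega$, with $\dot u=-(\xi\cdot{\bf n})\partial_{\bf n}u$ on $\partial\Omega$. Since $u=0$ on $\partial\Omega$, Green's formula gives
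$$\partial_\iota G_f=\int_\Omega f\dot u=\int_{\partial\Omega}\dot u\,\partial_{\bf n}u=-\int_{\partial\Omega}(\xi\cdot{\bf n})(\partial_{\bf n}u)^2 .$$
Changing variables to $\partial\cO$, we get (\ref{va.1}).
\end{proof}

We say that $\alpha$ is {\it regular} for $\iota$ if the following holds at every zero $(\alpha_\iota,\lambda_0)$ of the function $D$ in Proposition \ref{de1}. Locally $\{D=0\}$ is a graph $\lambda=\lambda(\zeta)$, and for each $f\in{\cal F}$,
\ekv{va.2}{G_f=\sum_{h=1}^{p_f}\frac{c_h(\zeta)}{(\lambda(\zeta)-\lambda)^h}+\hbox{holomorphic},}
where either $p_f=0$ or $c_{p_f}(\alpha_\iota)\ne0$. This is a Borel condition on $\alpha$, since it says that numbers of distinct zeros and orders of poles are locally constant in $\zeta$.

When the other parameters are frozen, the condition fails for only countably many values of $\alpha_\iota$. These come from the points where $\{D=0\}$ is not a graph, and from the isolated zeros of the leading coefficients in (\ref{va.2}). By Fubini's theorem, almost every $\alpha$ is regular for all $\iota\in I$, for the given $X$ and for all balls $X$ of integer radius $>a$. We restrict ourselves to such $\alpha$ from now on.

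\begin{prop}\label{va2}
Every resonance satisfies (\ref{re.7}). Let $g_l\in\cH$ be obtained from $u_l$ as $\tau f$ is obtained from $u$. Then $g_l\ne0$, and
\ekv{va.3}{\partial_\iota\lambda_l=\kappa(\lambda_l)\,\sigma_j\int_\Sigma\phi_\iota\,g_l^2 .}
\end{prop}

\begin{proof}
Let $\lambda_0$ be a resonance. Then $\kappa(\lambda_0)\ne0$, because in the case (M), $L(0)=-\Delta$ and $0$ is not a resonance. Let $X$ be a ball of integer radius.

Let $f\in{\cal F}$, and suppose that $\tau(\lambda)f$ has a pole of order $p\ge2$ at $\lambda_0$, with leading coefficient $0\ne g\in\cH$. By (\ref{ma.1}) we have $p_f\le p$. By (\ref{va.2}), $\partial_\iota G_f$ then has a pole of order at most $p+1<2p$. So (\ref{va.1}) shows that $\int\phi_\iota g^2=0$ for all $\iota\in I$. Letting $j\to\infty$ in Lemma \ref{ma3} we get $g=0$, a contradiction.

Since ${\cal F}$ is dense, $\tau$ has at most a simple pole, and by (\ref{ma.1}) so has $T$:
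$$T=\frac{\Pi}{\lambda_0-\lambda}+\hbox{holomorphic},\qquad\tau=\frac{\Pi'}{\lambda_0-\lambda}+\hbox{holomorphic}.$$
Moreover $\|\Pi f\|\le C(\lambda_0)\|\Pi'f\|$. Comparing the double poles in (\ref{va.1}), we get
\ekv{va.4}{\lambda'(\alpha_\iota)\,\langle\Pi f,f\rangle=\kappa(\lambda_0)\sigma_j\int_\Sigma\phi_\iota(\Pi'f)^2,\qquad\iota\in I .}
This holds first for $f\in{\cal F}$, and by continuity for all $f\in L^2(X)$.

If $\langle\Pi f,f\rangle=0$, then (\ref{va.4}) and Lemma \ref{ma3} give $\Pi'f=0$, hence $\Pi f=0$. A quadratic form on a complex space of dimension $2$ always has a non-trivial zero. So $\Pi$ has rank at most $1$. This is true for arbitrarily large balls, and $\Pi$ is symmetric, so (\ref{re.7}) follows.

For $\lambda_0=\lambda_l$ we now have $\Pi'f=\langle u_l,f\rangle g_l$ and $\langle\Pi f,f\rangle=\langle u_l,f\rangle^2$. Thus $g_l\ne0$, and (\ref{va.4}) becomes (\ref{va.3}).
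\end{proof}

In particular, $u_l$ does not vanish identically on $X$, for either choice of $X$.

\section{End of the proof of Theorem \ref{re1}}

We introduce the random quantities
$$\Xi(\lambda)=\sum_{\iota=(j,\nu)\in I}\ \sum_{k\in{\bf Z}^n}2^{-j(n+1)}\langle k\rangle^{-n-2}\Big(\frac{|\partial_\iota G_k(\lambda)|}{1+|G_k(\lambda)|}\Big)^{1/2},$$
$$\Upsilon(\varrho)=\sum_{\iota=(j,\nu)\in I}2^{-j(n+1)}\sum_{|\lambda_l|\le\varrho}|\partial_\iota\lambda_l| .$$
In each term we first take the expectation with respect to $\alpha_\iota$, whose density is bounded. By Proposition \ref{de1}, we can apply Lemma \ref{lo1} with $A=\varrho^C+C|k|$, and Lemma \ref{lo2} with $A=\varrho^C$. The weights make the sums over $\iota$ and $k$ converge, so
$${\bf E}\Big(\int_{|\lambda|\le\varrho}\Xi(\lambda)\,{\cal L}(d\lambda)+\Upsilon(\varrho)\Big)\le\varrho^C,\qquad\varrho\ge2 .$$
Divide by $\varrho^{C+1}$ and sum over $\varrho=2,4,8,\dots$. We see that almost surely there is $C_\alpha$ such that, with a new $C$,
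\ekv{ep.1}{\int_{|\lambda|\le\varrho}\Xi(\lambda)\,{\cal L}(d\lambda)+\Upsilon(\varrho)\le C_\alpha\varrho^C\qquad\hbox{for all }\varrho\ge2 .}
The rest of the proof is deterministic.

In view of (\ref{re.7}), the estimates (\ref{re.8}) and (\ref{re.9}) hold in any fixed disc with some $C_\alpha$. We may therefore assume that $|\lambda|\ge1$, so that $|\kappa|\ge1$. Let $j$ be the smallest integer with $2^j\ge2r^{C_0}$. Then $\sigma_j^{-1}\le M(\lambda)$ if $N$ is large enough. We allow $N$ to increase finitely many times below.

\paragraph{The resonant states.} Choose $f$ with $\langle u_l,f\rangle=1$. Multiply (\ref{ma.6}) by $|\lambda-\lambda_l|^2$ and (\ref{ma.1}) by $|\lambda-\lambda_l|$, and let $\lambda\to\lambda_l$. With $r$, $y$ and $j$ taken at $\lambda_l$, we get
$$\|g_l\|^2\le2\sum_\nu\Big|\int_\Sigma\phi_{j,\nu}g_l^2\Big|,\qquad\|u_l\|_{L^2(X)}\le r^Ce^{dy}\|g_l\| .$$
By (\ref{va.3}) and (\ref{ep.1}),
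$$\|g_l\|^2\le2\sigma_j^{-1}2^{j(n+1)}\Upsilon(r)\le C_\alpha M(\lambda_l).$$
This proves (\ref{re.8}).

\paragraph{The resolvent.} Let $|k|\le r^{C_1}$ and $g=\tau(\lambda)e_k$. By (\ref{ma.6}), (\ref{va.1}) and the definition of $\Xi$,
$$\|g\|^2\le2\sigma_j^{-1}\sum_\nu|\partial_{j,\nu}G_k|+C\le M\,\Xi^2\,(1+|G_k|)+C .$$
By (\ref{ma.1}),
$$|G_k|\le C\|Te_k\|\le r^C\big(e^{dy}\|g\|+e^{2dy}\big).$$
These two inequalities give $\|g\|\le M(1+\Xi)^2e^{dy}$. Using (\ref{ma.1}) once more, and then Lemma \ref{ma4}, we obtain
\ekv{ep.2}{\|T(\lambda)\|^{1/2}\le M(\lambda)e^{dy}\big(1+\Xi(\lambda)\big).}

Let $|\lambda_0|\ge3$. The function
$$\widetilde T(\lambda)=T(\lambda)-\sum_{|\lambda_l-\lambda_0|<2}\frac{u_l\otimes u_l}{\lambda_l-\lambda}$$
is holomorphic for $|\lambda-\lambda_0|<2$, so $\|\widetilde T\|^{1/2}$ is subharmonic there. We estimate its mean value over $|\lambda-\lambda_0|<1$. For $T$ we use (\ref{ep.1}) and (\ref{ep.2}). For the polar terms we use (\ref{re.8}), (\ref{de.4}) and the local integrability of $|\lambda|^{-1/2}$. This gives
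$$\|\widetilde T(\lambda_0)\|\le C_\alpha M(\lambda_0)e^{2dy(\lambda_0)}.$$
Adding back the polar terms, and using (\ref{re.8}) and (\ref{de.4}) again, we get (\ref{re.9}). \hfill$\Box$

\section{Proof of Theorems \ref{re2} and \ref{re3} and of the corollaries}

We fix $\alpha$ for which the conclusion of Theorem \ref{re1} holds, and constants may now depend on $\alpha$. By (\ref{de.4}) there are radii $\varrho_h\in[h,h+1]$, $h=2,3,\dots$, such that the circle $|\lambda|=\varrho_h$ is at distance $\ge h^{-C}$ from $\Res$. After increasing $N$,
\ekv{co.1}{\|T(\lambda)\|\le CM(\lambda)e^{2dy}\qquad\hbox{for }|\lambda|=\varrho_h .}

\paragraph{Proof of Theorem \ref{re2}.} By the energy estimate, $\|E(t)\|\le Ce^{Ct}$. For $c$ large, Fourier inversion gives
$$\int\varphi(t)\,1_XE(t)1_X\,dt=\frac1{2\pi}\int_{\Im\lambda=c}\widehat\varphi(\lambda)T(\lambda)\,d\lambda ,$$
and all resonances lie below the line of integration. Since $\varphi$ is supported in $]2d,\infty[$, the Paley--Wiener estimates give, for every $p$,
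\ekv{co.2}{|\widehat\varphi(\lambda)|\,M(\lambda)e^{2dy}\le C_p\,r^{-p},\qquad\Im\lambda\le c .}
Under (\ref{re.3}) we use here that, for a Gevrey function, $|\widehat\varphi(\lambda)|\le C\exp(-r^\theta-2dy)$ for some $\theta>0$.

Close the contour by the arcs $|\lambda|=\varrho_h$, $\Im\lambda\le c$. By (\ref{co.1}) and (\ref{co.2}) their contributions tend to $0$. The residue theorem and (\ref{re.7}) then give (\ref{re.10}). The series converges absolutely by (\ref{re.8}), (\ref{de.4}) and (\ref{co.2}).

In the case (P) with $m=1$, we have $\|VR_0(\lambda)1_{\cO}\|\le Ce^{Cy}/r$ by \cite[Theorem 3.1]{DyZw19}. At a resonance this norm is at least $1$. So $y(\lambda_l)\ge C^{-1}\ln|\lambda_l|$ for all but finitely many $l$. Under (\ref{re.2}) it follows that $\sum_l|e^{-i\lambda_lt}|\,\|u_l\|^2_{L^2(X)}$ converges, locally uniformly in $t$, when $t$ is large. Both sides of the asserted identity are then continuous in $t$, and by (\ref{re.10}) they are equal. \hfill$\Box$

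\paragraph{Proof of Theorem \ref{re3}.} Take $X=\cO$. Let $f_0\in H^1(\cO)'$ and $f_1\in L^2(\cO)$ satisfy
$$\langle f_0-i\lambda_lf_1,u_l\rangle=0\quad\hbox{for all }l .$$
We must show that $f_0=0$ and $f_1=0$. We regard $f_0$ as an element of $H^{-1}(\R^n)$ with support in $\overline\cO$, and put
$$F(\lambda)=\big(R(\lambda)(f_0-i\lambda f_1)\big)\big|_{\cO}\in L^2(\cO).$$
By (\ref{re.7}), $F$ is entire.

The transpose of $T(\lambda):L^2(\cO)\to H^1(\cO)$ is the map $f\mapsto R(\lambda)f|_{\cO}$ on $H^1(\cO)'$. So (\ref{ma.3}) and (\ref{co.1}) give $\|F(\lambda)\|\le Cr^CM(\lambda)$ on the circles $|\lambda|=\varrho_h$, and $F$ has order $0$. By (\ref{de.3}), $\|F(i\mu)\|=O(1/\mu)$ as $\mu\to+\infty$. An entire function of order $<1/2$ which is bounded on a half-line is constant, by the Phragm\'en--Lindel\"of principle. Hence $F=0$.

For large $\mu$, put $f=f_0+\mu f_1$ and $v=R(i\mu)f\in H^1(\R^n)$. Then $v=0$ in $\cO$, so
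$$\langle L(i\mu)v,\overline v\rangle=\langle f,\overline v\rangle=0 .$$
By (\ref{de.3}) we get $v=0$, hence $f=0$. Since this holds for all large $\mu$, both $f_0$ and $f_1$ vanish. \hfill$\Box$

\paragraph{Proof of Corollary \ref{re4}.} The Laplace transform of $w|_X$ is $T(\lambda)m(w_1-i\lambda w_0)$, and by assumption it is entire. Since $u_l\ne0$ on $X$, this gives $\langle u_l,m(w_1-i\lambda_lw_0)\rangle=0$ for all $l$. By (\ref{re.10}), for every Gevrey function $\varphi\in C_0^\infty(]2d,\infty[)$ we have in $X$
$$\int\varphi(t)w(t)\,dt=i\sum_l\widehat\varphi(\lambda_l)\,\langle u_l,m(w_1-i\lambda_lw_0)\rangle\,u_l=0 .$$
Such $\varphi$ are dense, so $w=0$ in $X$ for $t>2d$. \hfill$\Box$

\paragraph{Proof of Corollary \ref{re5}.} Take $X=\cO$. The Cauchy data of the generalized resonant modes span the same space ${\cal S}(V)$ as the vectors
\ekv{co.3}{\int_{|\lambda|=\varrho}\big(T(\lambda)f(\lambda),\,-i\lambda T(\lambda)f(\lambda)\big)\,d\lambda ,}
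where $f$ is a polynomial with values in $L^2(\cO)$ and the circle avoids the resonances. For fixed $f$ and $\varrho$, the vector (\ref{co.3}) depends continuously on $V$, on the open set of $V$ where it is defined. Hence, for $g\in H^1(\cO)\times L^2(\cO)$ and $p\ge1$, the set $\{V;\,\dist(g,{\cal S}(V))<1/p\}$ is open. It is dense by Theorem \ref{re3}, applied with (\ref{re.3}) and arbitrarily small $\delta$. We take the intersection over all $p$ and over a countable dense set of $g$. \hfill$\Box$

\end{document}
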